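\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Hs}{\mathsf H}
\newcommand{\Db}{\mathbf D}
\newcommand{\M}{\mathbb M}
\newcommand{\eb}{\mathbf e}
\newcommand{\e}{\varepsilon}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
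\newcommand{\bd}{\mathrm{bd}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Asymptotic completeness in the Cherenkov regime]{Asymptotic completeness in the Cherenkov regime\\of the massive Nelson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a non-relativistic particle coupled in a translation-invariant way to a massive Bose field in dimension $d\ge3$, with a smooth ultraviolet cutoff subject to an explicit size condition. We prove asymptotic completeness below any prescribed energy, provided that the coupling is weak enough. There is no restriction on the total momentum or on the number of emitted bosons, and no threshold is excluded. This describes the outcome of Cherenkov radiation: however fast it is initially, the particle emits finitely many free bosons and settles on a stable mass shell, essentially below the critical momentum. The proof rests on an almost monotone observable built from energy and momentum densities. We combine it with a local dressing transformation and with a form of Fermi's golden rule that is valid in the presence of other bosons.
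\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{General overview}
A particle that crosses a quantized field fast enough can shed energy by emitting bosons. For the translation-invariant Nelson model with massive bosons, Duerinckx and Shirley~\cite{DS} proved that this Cherenkov effect turns the mass shell of a fast particle into a resonance at weak coupling. This tells how the initial state decays, but not what it decays into. The expected answer is asymptotic completeness: every state should eventually consist of one stable dressed particle and finitely many free bosons. Proving this at weak coupling beyond the two-boson threshold is left open in~\cite{DS}.

For a confined particle, completeness is a theorem of Derezi\'nski and G\'erard~\cite{DG}. In the translation-invariant setting, the closest results are the following.
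\begin{enumerate}[---]
\item For massive bosons, the lowest spectral branches were described at weak coupling in~\cite{AMZ}, and completeness was proved in~\cite{GMR} for the model truncated to one boson. Using the Mourre estimate of~\cite{MR}, Dybalski and M{\o}ller~\cite{DM} proved completeness at any coupling below the two-boson threshold, where at most one boson can escape.
\item For massless bosons with an infrared cutoff, Fr\"ohlich, Griesemer, and Schlein~\cite{FGS} proved completeness at weak coupling in a regime where all bosons outrun the particle, which rules out Cherenkov emission.
\end{enumerate}
A very fast particle must emit many bosons, and three difficulties then appear. First, we face a many-body problem with non-quadratic dispersion relations, to which the methods of~\cite{SS,Graf} do not apply; see~\cite{DyG,BS}. Second, the particle can overtake bosons and absorb them again. Third, near the critical momentum it has unstable states with arbitrarily long lifetimes.

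\subsection{Description of the model}
Let $d\ge3$, $\mathfrak h:=L^2(\R^d)$, and let $\Fc$ be the bosonic Fock space over $\mathfrak h$, with vacuum $\Omega$ and number operator $N$. We write $x,p$ for the position and momentum of the particle, and $y,k$ for those of a boson. On $\Hc:=L^2(\R^d)\otimes\Fc$ we consider
\[H:=\tfrac12p^2+H_f+g\Phi(\rho_x),\qquad H_f:=\dG(\omega),\qquad\omega(k):=\sqrt{m^2+k^2},\quad m>0,\]
where $\Phi(\rho_x):=a^*(\rho_x)+a(\rho_x)$ and $\rho_x(k):=e^{-ik\cdot x}\rho(k)$. We assume that $\rho\in C_c^\infty(\R^d)$ is real and radial, and that for some $\Lambda>0$,
\begin{equation}\label{eq:hyp}
\{k:\rho(k)\ne0\}=\{k:|k|<\Lambda\},\qquad10\,\Lambda^2\omega(\Lambda)\le m^2.
\end{equation}
For a particle of mass $M$, the inequality reads $10\Lambda^2\omega(\Lambda)\le Mm^2$, so it holds for any given cutoff if the particle is heavy enough. Under~\eqref{eq:hyp}, a free particle can emit a boson with $\rho(k)\ne0$, conserving energy and momentum, if and only if
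\[|p|>P_\Lambda:=\tfrac{\omega(\Lambda)}\Lambda+\tfrac\Lambda2.\]

The operator $H$ commutes with the total momentum $P:=p+\dG(k)$. Its fibers are $H(P)=\frac12(P-\dG(k))^2+H_f+g\Phi(\rho)$. The space of dressed particles is
\[\Hc_\bd:=\int^\oplus\Hc_{\rm pp}(H(P))\,dP.\]
With $h_t:=e^{-it\omega}h$, the wave operators $W_\pm:\Hc_\bd\otimes\Fc\to\Hc$ are given by
\[W_\pm\big(\varphi\otimes a^*(h^1)\cdots a^*(h^n)\Omega\big):=\lim_{t\to\pm\infty}e^{itH}a^*(h^1_t)\cdots a^*(h^n_t)e^{-itH}\varphi.\]
They are isometric and intertwine $H$ with $H\otimes1+1\otimes H_f$, and likewise for the momenta. This standard fact is recalled in Section~\ref{sec:concl}.

\subsection{Main results}

\begin{theor}[Asymptotic completeness]\label{th:main}
Let $d\ge3$ and assume~\eqref{eq:hyp}. For every $E>0$ there is $g_0>0$ such that, for $0<|g|\le g_0$,
\[\operatorname{Ran}\mathbf1_{H<E}\subset\operatorname{Ran}W_+\cap\operatorname{Ran}W_-.\]
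In particular, the scattering operator $W_+^*W_-$ is unitary below the energy $E$.
\end{theor}

As $E$ is arbitrary, this includes initial momenta arbitrarily far above $P_\Lambda$. We also identify the possible final states of the particle.

\begin{cor}[Outcome of Cherenkov radiation]\label{cor:main}
Given $E,\e>0$, the following holds for all small enough $g\ne0$.
\begin{enumerate}[(i)]
\item For almost every $P$, the operator $H(P)$ has at most one eigenvalue below $E$, counting multiplicity, and it has none if $|P|>P_\Lambda+\e$.
\item In every state of energy below $E$, the outgoing dressed particle has momentum at most $P_\Lambda+\e$. If the initial state contains no boson with $|k|>\Lambda$ and its total momentum is supported in $|P|\ge P_0$, then the number of outgoing bosons lies between $(P_0-P_\Lambda-\e)/\Lambda$ and $(E+\e)/m$.
\end{enumerate}
\end{cor}

The limitations are as follows. The constant $g_0$ depends on $E$, and we say nothing about large coupling or about $d\le2$. The factor $10$ in~\eqref{eq:hyp} is not optimized, but the condition has a kinematic meaning. If $\Lambda^2\omega(\Lambda)>2m^2$, a boson emitted at the critical momentum travels together with the particle. We then expect the mass shell to lose its convexity, and our method does not apply.

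\subsection{Strategy}
Consider classical particles with positions $x_i$, momenta $p_i$, and energies $E_i$, which move freely and collide at points. If collisions conserve energy and momentum, then
\[\sum_i\big(\xi(x_i/t)\cdot p_i-\xi_0(x_i/t)E_i\big)\]
does not jump, even when the number of particles changes. In Section~\ref{sec:prop} we choose $\xi,\xi_0$ so that this quantity, corrected by a function of $x/t$, increases unless all particles move self-similarly. There are two exceptions.
\begin{enumerate}[---]
\item The particle may be supercritical. Section~\ref{sec:FGR} shows that this only happens for a small fraction of the time.
\item The particle may be near-critical and ahead of all bosons. Section~\ref{sec:run} shows that it then stays ahead forever, and treats these states separately.
\end{enumerate}
Errors due to the virtual cloud are removed by the dressing transformation of Section~\ref{sec:dress}. Completeness is deduced in Section~\ref{sec:compl}.

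The observable is a variant of the multipliers of Morawetz~\cite{Mor} and Graf~\cite{Graf}. Propagation estimates and the splitting of Fock space are used as in~\cite{SS,DG}. Lemma~\ref{lem:free} follows Iorio and O'Carroll~\cite{IO}. The relative bound~\eqref{eq:rel} is a bosonic analogue of an idea from the stability theory of frustration-free spin systems~\cite{MZ}.

\subsection{Notation}
We fix $E$ and take $g$ small. Constants in $\lesssim$ and $O(g)$ are independent of $g$. We view $a$ as a map $\Hc\to\Hc\otimes\mathfrak h$, so that $\dG(b)=a^*ba$, and we write $[a,W]:=aW-(W\otimes1)a$. We denote by $\Pi_\Omega$ the projection onto $L^2(\R^d)\otimes\Omega$, and set $\bar\Pi_\Omega:=1-\Pi_\Omega$. The local number operator is
\[\Nc:=\dG(\langle y-x\rangle^{-2d}).\]
Set $c_0:=\Lambda/\omega(\Lambda)$ and $r_j:=c_0+j\Lambda$, so that~\eqref{eq:hyp} reads $r_{10}\le1/c_0$. Let $B_1,B_2,B_3$ be the open balls of radii $\Lambda<\Lambda_1<\Lambda_2<\Lambda_3$, where $\Lambda_3$ is close to $\Lambda$ as required in Lemma~\ref{lem:class}. With $c:=\Lambda_3/\omega(\Lambda_3)$, we have $|\nabla\omega|=|k|/\omega\le c$ on $B_3$. Finally, $L$ is a large integer depending only on $d$, and all cutoffs are smooth with values in $[0,1]$.

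\section{Dressing transformation}\label{sec:dress}
We first remove the virtual cloud of a slow particle by a unitary map that acts near the particle. Let $Y=Y(p)$ vanish for $|p|\le r_6$ and equal $1$ for $|p|\ge r_7$. We say that an operator $W$ commuting with $P$ is \emph{local of size $\e$} if
\[\|W'\|+\|\langle y-x\rangle^L[a,W']\|\lesssim\e\]
for every iterated commutator $W'$, of order between $0$ and $L$, of $W$ or $W^*$ with $x,p,H_f$.

\begin{prop}\label{prop:dress}
There are a unitary $U$, acting trivially on the modes outside $B_1$, and a radial function $T_g=\frac12p^2+O_{C^L}(g^2)$ such that
\[\Hs:=U^*HU=H_0+V,\qquad H_0:=T_g(p)+H_f,\]
with the following properties.
\begin{enumerate}[(i)]
\item The operators $p^\alpha(U-1)$ and $p^\alpha(V-g\Phi(\rho_x))$ are local of size $|g|$ for $|\alpha|\le L$.
\item With $V':=i[V,x]$ and $S:=[a,V]$,
\begin{multline*}
\|V\phi\|+\|\langle p\rangle V'\phi\|+\|\langle y-x\rangle^{d+1}S\phi\|+\|\langle y-x\rangle^{d+1}[x,S]\phi\|\\
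\lesssim|g|\big(\|\Nc^{1/2}\phi\|+\|Y\phi\|\big).
\end{multline*}
\item $|\langle\phi',[V,Y]\phi\rangle|\lesssim|g|\big(\|\Nc^{1/2}\phi'\|+|g|\|\phi'\|\big)\big(\|\Nc^{1/2}\phi\|+|g|\|Y\phi\|\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
Modes outside $B_1$ are ignored in this proof.

\step1 Dressed states.\\
For $|P|\le r_9$, we seek an eigenvector $\Omega+\chi_P$ of $H(P)$ with eigenvalue $\frac12P^2+\Sigma_g(P)$, where $\chi_P=(\chi_P^{(n)})_{n\ge1}$ is supported in $|k_j|\le\Lambda$. On this set, with $q:=\sum_jk_j$,
\[\Delta_n:=\tfrac12q^2-P\cdot q+\textstyle\sum_j\omega(k_j)\ge nm(1-c_0r_9)\gtrsim n.\]
The eigenvalue equation reads
\[\Sigma_g=g\langle\rho,\chi^{(1)}\rangle,\qquad\chi=-\Delta^{-1}\big(g\rho+g\bar\Pi_\Omega\Phi(\rho)\chi-\Sigma_g\chi\big).\]
All derivatives of $1/\Delta_n$ in $(P,k)$ are $O(1/n)$, while $\Phi(\rho)$ costs a factor $\sqrt n$. For any $\nu$ and small $g$, this is therefore a contraction on a small ball for the norm $\sum_nn^\nu\max_{|\alpha|\le\nu}\sup_P\|\partial^\alpha\chi_P^{(n)}\|_{L^2}$. The solution is real and rotation covariant, and $\chi=-g\rho/\Delta_1+O(g^2)$.

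Let $\vartheta$ be radial, equal to $1$ for $|P|\le r_8$, and supported in $|P|<r_9$. Set $T_g:=\frac12P^2+\vartheta\Sigma_g$, and let $\Psi_P$ be the normalization of $\Omega+\vartheta\chi_P$. Then
\begin{equation}\label{eq:quasi}
(H(P)-T_g(P))\Psi_P=g(1-\vartheta(P))\rho+O(g^2),
\end{equation}
and the left-hand side vanishes for $|P|\le r_8$.

\step2 A class of local operators.\\
Transport the harmonic oscillator to $L^2(B_1)$ by the diffeomorphism $k\mapsto k(\Lambda_1^2-k^2)^{-1/2}$. This gives an operator $\mathfrak n\ge1$ with eigenbasis $(e_j)_{j\ge1}$ and eigenvalues of order $j^{1/d}$. Extended by zero, the $e_j$ are smooth, and their $C^l$ norms grow polynomially in $j$. For smooth $b(k)$ the operator $\mathfrak n^sb\,\mathfrak n^{-s}$ is bounded, and for $b=e^{ik\cdot x}$ its norm grows polynomially in $x$.

For $\beta\in\mathbb Z^d$, let $1_\beta$ restrict $x$ to the unit cube at $\beta$. Let $\mathfrak A_\nu$ be the space of bounded operators $W$ that commute with $P$ and satisfy
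\[\|\ad_{X_1}\cdots\ad_{X_l}(W)\,1_0\|\le C\textstyle\prod_i|X_i|,\qquad l\le\nu.\]
Here each $X_i$ is either $H_f$ or a component of $x,p$, with $|X_i|:=1$, or else $a(e_j)$ or $a^*(e_j)$, with $|X_i|:=j^{-\nu}$. Let $\mathfrak V_\nu$ be the space of families $(\chi_P)_P$ in $\Fc$ such that $(1+\dG(\mathfrak n))^\nu\partial_P^\alpha\chi_P$ is bounded for $|\alpha|\le\nu$. We drop the index $\nu$. Each of the finitely many operations below yields any prescribed order if its input has a high enough order, and Step~1 provides an input of any order.

Commutators with $x$ show that the blocks $1_{\beta'}\ad_{X_1}\cdots\ad_{X_l}(W)1_\beta$ decay to high order in $\beta-\beta'$, when the modes are centered at $\beta$. Moving the center of the modes costs a power of the distance. By Leibniz's rule and Schur's test, $\mathfrak A$ is thus stable under products, adjoints, and $W\mapsto(1+W)^{-1}$ for $\|W\|\le\frac12$, and its elements are local. Moreover, the family $W\Omega:=(W(P)\Omega)_P$ lies in $\mathfrak V$. Indeed, $a(e_{j_1})\cdots a(e_{j_l})W\Pi_\Omega$ is an iterated commutator applied to $\Pi_\Omega$, and $x$ acts as $i\nabla_P$.

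\step3 Local operators with a prescribed action on the vacuum.\\
We construct a bounded linear map $\Pc:\mathfrak V\to\mathfrak A$ such that $\Pc(\chi)\Omega=\chi$, and $\Pc(\chi)^*\Omega=0$ if $\chi\perp\Omega$. For $0\le w\le1$ on $L^2(B_1)$, set $A_l:=\Gamma(1-w)^{1/2}(w^{1/2}a)^{\otimes l}$. The binomial formula gives $\sum_lA_l^*A_l/l!=\Gamma(1)=1$. Hence, for any kernel $K$ mapping $l$ variables to $n$ variables,
\begin{equation}\label{eq:wick}
\|A_n^*KA_l\|\le\sqrt{n!\,l!}\,\|K\|.
\end{equation}
Split $\chi=\sum_{r\ge1}\chi_r$ according to $\dG(\mathfrak n)\in[r-1,r)$. Then $\chi_r$ has at most $r$ bosons, all in modes with $\mathfrak n\le r$. For the term $\chi_r$, take $w:=\min(1,(r/\mathfrak n)^s)$ with $s$ large, translate all field operators to the point $x$, and set
\[\Pc(\chi):=\sum_r\sum_{n\le r}\tfrac1{\sqrt{n!}}A_n^*A_0\,\chi_r^{(n)}(p).\]
The two claimed identities are clear. Commutators with $x$ only differentiate $\chi(p)$. The other commutators preserve the form $A_n^*KA_l$, where commuting with $p$ amounts to commuting with $-\dG(k)$:
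\begin{enumerate}[---]
\item For $b=k$ or $\omega$, we have $[\dG(b),\Gamma(1-w)]=-a^*[b,w]\Gamma(1-w)a$ and $\|w^{-1/2}bw^{1/2}\|\lesssim r^{s/2}$.
\item A commutator with $a(e_j)$ or $a^*(e_j)$ contracts $K$ with $w^{1/2}e_j$ or appends this vector to $K$, and $\|w^{1/2}e_j\|\lesssim(rj^{-1/d})^{s/2}$.
\end{enumerate}
Each operation changes $n,l$ by at most one and costs a power of $r$. By~\eqref{eq:wick} and the decay of $\chi_r$, we get $\Pc(\chi)\in\mathfrak A$.

Multiplication by $a(\rho)$ or $a^*(\rho)$ also preserves this form, since $\|w^{-1/2}\rho\|\lesssim1$. If $\chi$ has compact support in $P$, write $\chi(p)$ as a Fourier integral of translations in $x$. It follows that the products of $\Pc(\chi)$ with $p^\alpha$ or $\Phi(\rho_x)$, on either side, belong to $\mathfrak A$.

\step4 Construction of $U$.\\
The families $\eta:=\frac12(\Psi-\Omega)$ and $\zeta:=\frac12(\Psi+\Omega)$ are orthogonal at each $P$. The operator $D:=1+\Pc(\eta)$ is invertible and $D\Omega=\zeta$, so $D^*\eta\perp\Omega$. Set
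\[B:=\Pc(D^*\eta),\qquad G:=(D^*)^{-1}(B-B^*)D^{-1},\qquad U:=(1+G)(1-G)^{-1}.\]
Then $G^*=-G$ and $G\zeta=\eta$. Hence $U$ is unitary and $U\Omega=\Psi$.

The operator $U-1$ is a finite sum of products in $\mathfrak A$ that begin with $\Pc(\eta)$, $B$, or their adjoints. It is also a finite sum of products that end with such a factor. As $\eta$ has compact support, Step~3 shows that $p^\alpha(U-1)$ and $p^\alpha[H,U]$ are $O(g)$ in $\mathfrak A$. Since $V=g\Phi(\rho_x)+U^*[H,U]+\frac12p^2-T_g(p)$, this proves~(i). Note that $V\Omega=U^*(H-T_g(P))\Psi$ vanishes for $|P|\le r_8$.

\step5 Relative bounds.\\
Let $X$ be an $N^{1/2}$-bounded operator on $L^2(\R^d)\otimes\Fc$ with $X\Pi_\Omega=0$. Assume that its commutators with $a(e_j)$ and $a^*(e_j)$ have norm at most $\e j^{-\nu}$, with $\nu\ge2$. We claim that
\begin{equation}\label{eq:rel}
\|X\phi\|\lesssim\e\textstyle\sum_jj^{1-\nu}\|a(e_j)\phi\|.
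\end{equation}
We may assume that $\phi$ involves finitely many bosons and modes. Let $\phi_j$ be its component in which $j$ is the first occupied mode. Introduce a second Fock space, with operators $b,b^*$, and the rotation $R_s$ generated by $\sum_{i\ge j}(b^*(e_i)a(e_i)-a^*(e_i)b(e_i))$. The vector $R_{\pi/2}(\phi_j\otimes\Omega)$ has the vacuum in the first Fock space, so $X\otimes1$ annihilates it. Differentiating $R_s^*(X\otimes1)R_s$ gives
\[\|X\phi_j\|\lesssim\e\textstyle\sum_{i\ge j}i^{-\nu}\big(\|\phi_j\|+\|a(e_i)\phi_j\|\big).\]
As $\|\phi_j\|\le\|a(e_j)\phi\|$ and $\|a(e_i)\phi_j\|\le\|a(e_i)\phi\|$, summing over $j$ proves~\eqref{eq:rel}.

Apply this to the blocks $1_{\beta'}X1_\beta$, with modes centered at $\beta$, and use Schur's test. For $X$ of size $\e$ in $\mathfrak A$ with $X\Pi_\Omega=0$, we obtain
\begin{equation}\label{eq:rel2}
\|X\phi\|\lesssim\e\|\langle y-x\rangle^{-2d}a\phi\|.
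\end{equation}
The same holds if $X$ also contains terms $\e\varphi_1(p)\Phi(\rho_x)\varphi_2(p)$ with cutoffs $\varphi_i$, whose field commutators obey the same bounds.

Multiplied on the right by $1-Y$, the operators $V$, $pV'$, $[a(h),V]$, $[a(h),V']$ all vanish on the vacuum sector. Expanding the blocks of $S$ in the modes centered at $\beta$, we get~(ii) for $(1-Y)\phi$. For $Y\phi$, it follows from~(i) and from $\|\Nc^{1/2}Y\phi\|\lesssim\|\Nc^{1/2}\phi\|$.

For~(iii), set $\chi:=[V,Y]\Omega=(1-Y)V\Omega$. This family is orthogonal to $\Omega$ and supported in $|P|\ge r_8$. It is $O(g^2)$ by~\eqref{eq:quasi}, because $Y(P-k)=1$ for $|P|\ge r_8$ and $|k|\le\Lambda$. The antisymmetric operator $X:=[V,Y]-\Pc(\chi)+\Pc(\chi)^*$ satisfies $X\Pi_\Omega=0$. By~\eqref{eq:rel2} and the monotonicity of the square root,
\[|X|\lesssim|g|\,\dG(\langle y-x\rangle^{-4d})^{1/2}\le|g|\,\Nc.\]
Finally, $\Pc(\chi)=\Pc(\chi)Y$, and~\eqref{eq:rel2} applies to $\Pc(\chi)^*$ with $\e=g^2$. This proves~(iii).
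\end{proof}

\section{Instability of supercritical particles}\label{sec:FGR}
We show that in an approximate eigenstate the particle is unlikely to be supercritical, whatever the bosons around it. We start with estimates for the free dynamics.

\begin{lem}\label{lem:free}
Let $T-\frac12p^2$ be small in $C^L$, let $H_T:=T(p)+H_f$, and let $R:=(H_T-\lambda-i\eta)^{-1}$ with $\lambda\in\R$, $\eta>0$. On the $n$-boson sector, with constants depending on $n$,
\begin{equation}\label{eq:IO}
\|\Nc^{1/2}e^{-itH_T}\Nc^{1/2}\|\lesssim\langle t\rangle^{-d/2},\qquad\|\Nc^{1/2}R\,\Nc^{1/2}\|\lesssim1,\qquad\|\Nc^{1/2}R\|\lesssim\eta^{-1/2}.
\end{equation}
Moreover, with $w_j:=\langle y_j-x\rangle^{-d}$ and $\mathsf v_j:=\nabla\omega(k_j)-\nabla T(p)$, for $0<\delta\le1$,
\begin{equation}\label{eq:Hardy}
\|w_j\phi\|\lesssim(\delta^{1/2}+\eta^{1/2}\delta^{-1})\|\mathsf v_j\phi\|+\eta^{-1/2}\|(H_T-\lambda)\phi\|.
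\end{equation}
\end{lem}

\begin{proof}
For $i\ne j$, the boson evolutions can be moved past the weights, so that $\|w_ie^{-itH_T}w_j\|=\|w_ie^{-itT(p)}w_j\|$. For $i=j$, we fix $K=p+k_j$ and are left with the dispersion relation $T(K-k)+\omega(k)$. In both cases the phase is uniformly convex with bounded higher derivatives, so the $L^1\to L^\infty$ dispersive estimate gives the first bound. The second follows by integration, and the third from $\eta RR^*=\Ima R$.

For~\eqref{eq:Hardy}, split $\phi$ according to whether $|\mathsf v_j|\le\delta$. At fixed $K$, the map $k_j\mapsto\mathsf v_j$ is uniformly expanding, so $\int_{|\mathsf v_j|\le\delta}|\mathsf v_j|^{-2}dk_j\lesssim\delta$ as $d\ge3$. The Cauchy--Schwarz inequality then bounds the first part. The second part $\phi'$ equals $R(H_T-\lambda-i\eta)\phi'$ and satisfies $\|\phi'\|\le\delta^{-1}\|\mathsf v_j\phi\|$.
\end{proof}

\begin{prop}[Fermi's golden rule]\label{prop:FGR}
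For $P'>P_\Lambda$ and $\e>0$, there is $C_\e$ such that the following holds for all small $g\ne0$ and all $\lambda\le E+3$. If $\phi\in D(H)$ and $\mathsf a\ge0$ satisfy
\[|\langle\phi',(H-\lambda)\phi\rangle|\le\mathsf a\big(|g|\|\Nc^{1/2}\phi'\|+g^2\|\phi'\|\big)\qquad\text{for all $\phi'$},\]
then $\|\mathbf1_{|p|\ge P'}\phi\|\le\e\|\phi\|+C_\e\mathsf a$.
\end{prop}

\begin{proof}
It suffices to show that $\mathbf1_{|p|\ge P'}\phi\to0$ along any sequence with $g\to0$, $\|\phi\|=1$, $\mathsf a\to0$. By duality,
\[(H-\lambda)\phi=f+\Nc^{1/2}f',\qquad\|f\|=o(g^2),\quad\|f'\|=o(g).\]
Let $\phi_n$ be the $n$-boson component of $\phi$. For fixed $n$, we have $(\frac12p^2+H_f-\lambda)\phi_n\to0$. Hence $\phi_n$ concentrates on bounded momenta, and $\Nc^{1/2}\phi_n\to0$ by~\eqref{eq:IO}. Define
\[\Sigma(p):=i\int_0^\infty\!\!\int\rho(k)^2e^{-it(\omega(k)+\frac12k^2-p\cdot k)}\,dk\,dt.\]
This function is bounded and continuous. Its imaginary part is nonnegative, and it is positive for $|p|>P_\Lambda$ by~\eqref{eq:hyp}. We prove by downward induction that
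\begin{equation}\label{eq:ind}
\|\Nc^{1/2}\phi_{>n}\|=O(g),\qquad a(\rho_x)\phi_{n+1}=-g\Sigma(p)\phi_n+o(g).
\end{equation}

\step1 Initialization.\\
Choose $n_0$ such that $H-\lambda\gtrsim N$ as a form on $\{N\ge n_0\}$. Testing the equation with $\phi_{\ge n_0}$ and then with $\phi_{>n_0}$ gives $\|N^{1/2}\phi_{\ge n_0}\|=O(g)$ and $\|N^{1/2}\phi_{>n_0}\|=o(g)$. This is~\eqref{eq:ind} for $n=n_0$.

\step2 Vanishing of the flux.\\
Assume~\eqref{eq:ind}. Testing the equation with $\phi_{>n}$ and taking the imaginary part, we get $g\Ima\langle a(\rho_x)\phi_{n+1},\phi_n\rangle=o(g^2)$, that is,
\begin{equation}\label{eq:flux}
\langle\phi_n,\Ima\Sigma(p)\,\phi_n\rangle\to0.
\end{equation}

\step3 Induction step.\\
By~\eqref{eq:flux}, we have $\Sigma\phi_n=s\phi_n+o(1)$, where $s$ is a mollification of $\Rea\Sigma$ at a scale tending to zero so slowly that $g^2s\to0$ in $C^L$. With $T:=\frac12p^2-g^2s$, the $n$th component of the equation becomes
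\[(H_T-\lambda)\phi_n=-ga^*(\rho_x)\phi_{n-1}+\Nc^{1/2}f_n'+r,\qquad\|r\|\le\eta,\]
for some $0<\eta=o(g^2)$. Applying $R$ and using~\eqref{eq:IO}, we find
\[\Nc^{1/2}\phi_n=-g\,\Nc^{1/2}R\,a^*(\rho_x)\phi_{n-1}+o(g).\]
This gives the first part of~\eqref{eq:ind} for $n-1$. For the second, write
\[a(\rho_x)R\,a^*(\rho_x)\phi_{n-1}=i\int_0^\infty e^{it\lambda-\eta t}a(\rho_x)e^{-itH_T}a^*(\rho_x)\phi_{n-1}\,dt.\]
The integrand is $O(\langle t\rangle^{-d/2})$, so we may pass to the limit at fixed $t$. If the annihilated boson is the one just created, we obtain $\Sigma(p)\phi_{n-1}+o(1)$, because $(H_T-\lambda)\phi_{n-1}\to0$. Otherwise, a boson of $\phi_{n-1}$ must be near the particle at time $t$. This contribution tends to zero, since $\Nc^{1/2}\phi_{n-1}\to0$ and since $w_je^{-itH_T}\mathbf1_{|y_j-x|\ge\ell}\langle p\rangle^{-1}\to0$ in norm as $\ell\to\infty$.

Thus~\eqref{eq:flux} holds for all $n\le n_0$, and the conclusion follows.
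\end{proof}

\section{Runaway states}\label{sec:run}
We now isolate the states in which the particle stays ahead of the bosons. Until Section~\ref{sec:concl}, we work with the dressed Hamiltonian $\Hs$.

\subsection{Slow observables}\label{sec:slow}
Write $\psi_t:=e^{-it\Hs}\psi$ and $\Db:=\partial_t+i[\Hs,\cdot]$, and set
\[u:=x/t,\qquad z:=y/t,\qquad v:=\nabla T_g(p),\qquad\dot x:=\Db x=v+V'.\]
Let $\Hc_E$ be the space of vectors with energy below $E$ and all boson momenta in $B_2$. The space of \emph{asymptotic vacua} is
\[\Kc:=\{\psi\in\Hc_E:a(h_t)\psi_t\to0\text{ as $t\to\infty$, for all $h\in\mathfrak h$}\}.\]
Modes outside $B_1$ are free, so they are empty on $\Kc$.

We use semiclassical calculus with parameter $1/t$, including the sharp G{\aa}rding inequality and defect measures~\cite{Z}. Let $\varpi\in C_c^\infty(B_3)$ equal $1$ near $\bar B_2$, and let $\Op(b)$ be the Weyl quantization of $b(y/t,k)\varpi(k)$. Constants in $O(t^{-\alpha})$ may depend on $g$. Observables are tacitly multiplied on both sides by smooth compactly supported functions of $\Hs$, equal to $1$ on the energy range under consideration. Powers of $\Hs$ and $H_0$ have the same domains, so polynomial factors in $p,N,H_f$ are harmless in error terms.

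For a one-boson operator $b=b^*$ and a smooth function $\varphi$, we have
\begin{equation}\label{eq:comm}
i[V,\dG(b)]=2\Rea(iS^*ba),\qquad\Db\varphi(u)=\tfrac1t\nabla\varphi(u)\cdot(\dot x-u)+O(t^{-2}).
\end{equation}
By locality, the first expression is $O(t^{-2})$ if $b$ is supported at a distance of order $t$ from the particle. We call \emph{slow} the observables $\Hs$, $P$, $\dG(1-\varpi)$, $\varphi(u)$, the observables $\varphi(u)\dG(\Op b)$ with $b$ vanishing for $z$ near $\supp\varphi$, and their sums, products, and smooth functions. They have the following properties.
\begin{enumerate}[---]
\item Their Heisenberg derivatives and mutual commutators are $O(1/t)$. In particular, up to $O(1/t)$, they do not enlarge the range of energies and boson momenta of a vector in $\Hc_E$ by more than any fixed margin. Symbol inequalities thus need only be checked where $\varpi=1$.
\item Each of them differs by $O(g)$ from its value at $g=0$. The latter is a semiclassical operator on finitely many sectors. We denote its principal symbol by a superscript $0$.
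\item They preserve the property $a(h_t)\phi_t\to0$ of a bounded family $\phi_t$. For the generators, this follows from $\|[a(h_t),V]\|\to0$ and $\Op(b)h_t=h'_t+o(1)$ with $h'=b(\nabla\omega,k)\varpi h$. The general case follows by polynomial approximation.
\end{enumerate}
Let $\M F$ be the limit of $\frac1{\log\tau}\int_1^\tau F(t)\frac{dt}t$ along a fixed ultrafilter as $\tau\to\infty$. For $\psi\in\Hc_E$, let $\mu_\psi$ be the defect measure of $\psi_t$ with respect to $\M$. It is a measure on configurations $(u,p;z_1,k_1;\ldots;z_n,k_n)$, $n\ge0$.

\subsection{Monotone cutoffs}
Fix a unit vector $\eb$ and radii $c<r<r'\le r_3$, and set $\e:=(r'-r)/10$. Choose monotone cutoffs as follows.
\begin{enumerate}[---]
\item $\theta_{\rm in}$ is radial and falls from $1$ to $0$ for $r+\e<|z|<r+2\e$.
\item $\tilde\theta$ and $\theta$ rise from $0$ to $1$ in $(r+3\e,r+4\e)$ and $(r+5\e,r+6\e)$, respectively, and $\sqrt{\theta'}$ is smooth.
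\item $\Theta$ falls from $1$ to $0$ strictly between $\frac12(\frac1c-r-9\e)^2$ and $\frac12(\frac1c-r-8\e)^2$.
\end{enumerate}
With $\omega_\eb:=\omega-k\cdot\eb/c$, which is nonnegative on $B_3$, define
\[X:=\Hs-\tfrac1cP\cdot\eb+\tfrac1{2c^2}-\tilde\theta(u\cdot\eb)\,\dG(\Op(\theta_{\rm in}\omega_\eb)),\qquad Z_\eb:=\Theta(X)\theta(u\cdot\eb)\Theta(X).\]
These observables are slow, and
\[X^0=\tfrac12|p-\tfrac1c\eb|^2+\textstyle\sum_j\big(1-\tilde\theta(u\cdot\eb)\theta_{\rm in}(z_j)\big)\omega_\eb(k_j).\]
Hence $Z_\eb^0=1$ on the set
\begin{equation}\label{eq:core}
u\cdot\eb\ge r',\qquad|p-\tfrac1c\eb|\le\tfrac1c-r',\qquad|z_j|\le r\text{ for all $j$},
\end{equation}
which we call the \emph{core} of $Z_\eb$. Shifting $\theta$ and $\Theta$ slightly gives cutoffs $\check Z_\eb,\hat Z_\eb$ of the same type with $\check Z_\eb(1-Z_\eb)=O(1/t)$ and $Z_\eb(1-\hat Z_\eb)=O(1/t)$.

We also need a cutoff to a large cone. Let $R-1$ be a bound for $1+|\dot x|$ at energies below $E+2$. Define $Z_0:=\Theta(X)\theta(|u|)\Theta(X)$ with $X:=\tilde\theta(|u|)\dG(\Op\theta_{\rm far})$, where now $\theta$ and $\tilde\theta$ fall from $1$ to $0$ in $(R,R+1)$ and $(R+2,R+3)$, $\theta_{\rm far}$ rises for $R+4<|z|<R+5$, and $\Theta$ falls in $(0,\frac12)$. The outermost energy cutoff in $Z_0$ equals $1$ below $E+1$ and vanishes above $E+2$.

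\begin{lem}\label{lem:mono}
Let $Z=Z_\eb$ or $Z_0$. There are self-adjoint $\eta_1,\eta_2$, commuting with slow observables up to $O(t^{-1/2})$, and a bounded $\mathsf b$ such that, on vectors with boson momenta in $B_2$,
\[t\,\Db Z=\eta_1^2+\eta_2\mathsf b\,\eta_2+O(\tfrac1t)\gtrsim\eta_1^2+\eta_2^2-O(\tfrac1t).\]
Hence $\int_1^\infty\|\eta_i\psi_t\|^2\frac{dt}t\le C_g\|\psi\|^2$ on $\Hc_E$. The strong limits $Z^+:=\lim_{t\to\infty}e^{it\Hs}Ze^{-it\Hs}$ exist on $\Kc$, preserve $\Kc$, and commute with each other.
\end{lem}

\begin{proof}
Consider $Z_\eb$. Where $\tilde\theta=1$, we have $t\Db X=-\mathsf B+O(1/t)$ with
\[\mathsf B:=\tilde\theta\,\dG\big(\Op(\omega_\eb\,\nabla\theta_{\rm in}\cdot(\nabla\omega-z))\big).\]
This observable is slow and its symbol is nonnegative, since $r>c$. Therefore
\[t\Db Z_\eb=2\theta\,|\Theta\Theta'|(X)\,\mathsf B+\Theta(X)\sqrt{\theta'}\,(\dot x-u)\cdot\eb\,\sqrt{\theta'}\,\Theta(X)+O(\tfrac1t).\]
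The first term is slow and nonnegative up to $O(1/t)$. Let $\eta_1$ be the square root of the positive part of its real part, and let $\eta_2:=\Rea(\sqrt{\theta'}\,\Theta(X))$. We have $X\ge\frac12|p-\eb/c|^2-O(g)-O(1/t)$. For small $g$, this gives
\begin{equation}\label{eq:fast}
\dot x\cdot\eb\ge r+7\e\qquad\text{as a form on the range of $\Theta(X)$},
\end{equation}
up to $O(1/t)$, whereas $u\cdot\eb\le r+6\e$ on $\supp\theta'$. This proves the inequality. The same computation applies to $Z_0$, using $|\dot x|\le R-1$.

Integration and the Cauchy--Schwarz inequality give the integral bound and the existence of the limits. Their properties follow from Section~\ref{sec:slow}.
\end{proof}

The lemma also holds for $Z_0$ with $t$ replaced by $t+\tau$. Taking $\tau=t$, we get
\[\langle\psi_t,Z_0(2t)\psi_t\rangle\ge\langle\psi,Z_0(t)\psi\rangle-O(\tfrac1t).\]
The right-hand side is $\|\psi\|^2-O(1/t)$ if $\psi$ has finite moments in $x,y$. We henceforth double all radii in $Z_0$. Then
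\begin{equation}\label{eq:maxvel}
\|(1-Z_0)\psi_t\|^2=O(\tfrac1t)\quad\text{for $\psi$ in a dense subset of $\Hc_E$}.
\end{equation}
In particular, $(1-Z_0)\psi_t\to0$ for all $\psi\in\Hc_E$. Thus $\mu_\psi$ has mass $\|\psi\|^2$, and on its support all positions are smaller than $R_1:=2R+11$.

\subsection{Runaway asymptotic vacua}

\begin{lem}\label{lem:run}
If $\psi\in\Kc$ lies in the closure of the range of $Z_\eb^+$, then $\M\|\bar\Pi_\Omega\psi_t\|^2\le o(1)\|\psi\|^2$, where $o(1)\to0$ as $g\to0$ uniformly in $\psi$.
\end{lem}

\begin{proof}
Let $\|\psi\|=1$. We have $(1-\hat Z_\eb)\psi_t\to0$, hence $\int(1-\hat Z_\eb^0)^2d\mu_\psi=O(g)$. We drop the hats.

\step1 No boson is left behind.\\
Let $\theta_1$ fall from $1$ to $0$ in $(-\e,-\e/2)$. On $\Hc\otimes\mathfrak h$, with the Hamiltonian $\Hs^{(1)}:=\Hs+\omega(k)$, consider
\[B:=\Theta(X)\,\theta(u\cdot\eb)\,\theta_1((z-u)\cdot\eb)\,\Theta(X),\]
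where $z$ refers to the extra boson. We compress it to momenta in $B_2$. Compared with Lemma~\ref{lem:mono}, the derivative $t\Db B$ has one more term, which contains $|\theta_1'|(\dot x-\nabla\omega+z-u)\cdot\eb$ and is nonnegative by~\eqref{eq:fast}. Thus $\Db B\ge-O(t^{-2})$.

The vector $a\psi_t$ solves $(i\partial_t-\Hs^{(1)})a\psi_t=S\psi_t$. Moreover $BS=O(t^{-2})$, since $S$ is localized at the particle and $\Theta(X)$ has bounded iterated commutators with $x$. The nonnegative form $\Db B+Ct^{-2}$ is therefore integrable along $a\psi_t$ and along all orbits of $\Hs^{(1)}$. By the Cauchy--Schwarz inequality, both $e^{it\Hs^{(1)}}Ba\psi_t$ and $e^{it\Hs^{(1)}}Be^{-it\Hs^{(1)}}$ converge strongly. As $\psi\in\Kc$, the vector $e^{it\Hs^{(1)}}a\psi_t$ tends weakly to zero. Hence $Ba\psi_t\to0$.

Removing a boson can only increase $Z_\eb^0$. Passing to symbols, we deduce that $\int\sum_j\theta_1((z_j-u)\cdot\eb)\,d\mu_\psi=o(1)$.

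\step2 Virial identity.\\
Let $\varphi\in C_c^\infty(\R)$ be the identity on $[-2R_1,2R_1]$. The observable $\dG(\Op\varphi((z-u)\cdot\eb))$ is bounded, so the expectation of $t$ times its Heisenberg derivative has zero mean. By~\eqref{eq:comm} and locality, this gives
\[\int\textstyle\sum_j\big(\nabla\omega(k_j)-p-z_j+u\big)\cdot\eb\;d\mu_\psi=O(g).\]
Outside a set of measure $o(1)$, we have $p\cdot\eb\ge r+8\e$ and $(z_j-u)\cdot\eb\ge-\e$, so each term of the sum is at most $-7\e$. The sum is bounded in $L^2(\mu_\psi)$ by the energy bound. Hence $\mu_\psi(n\ge1)=o(1)$.
\end{proof}

\section{Propagation estimate}\label{sec:prop}
Outside the runaway states, we show that all velocities agree with the rescaled positions. Let $\mathcal I$ be a fine enough finite set of directions. In this section, the cutoffs $Z_\eb$, $\eb\in\mathcal I$, are built with $(r,r')=(r_2,r_3)$, and we set
\[\Zc:=Z_0\textstyle\prod_{\eb\in\mathcal I}(1-Z_\eb).\]

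\subsection{Classical inequalities}
Define $\sigma$ by $1/\sigma:=1/c_0-\Lambda/4$. Then $c_0<\sigma<r_1$, $\sigma\Lambda\le\frac19$, and $P_\Lambda=1/\sigma+\frac34\Lambda$. Choose a smooth nondecreasing function $s(r)\le\min(r,\sigma)$ with $s(r)=r$ for $r\le(c_0+\sigma)/2$ and $s(r)=\sigma$ for $r\ge r_1$. Set $\mathbf s(z):=s(|z|)\hat z$, where $\hat z:=z/|z|$.

Let $K:=(\nabla T_g)^{-1}$ and $\gamma(r):=r-\frac12\sigma r^2$. Choose a smooth radial vector field $\mathbf w$ such that
\[\mathbf w(u)=K(u)-\mathbf s(u)T_g(K(u))\quad\text{for $|u|\le r_5$},\]
and which is uniformly close to $\gamma(\min(|u|,1/\sigma))\hat u$ for $|u|\ge r_4$. The two expressions agree on the overlap at $g=0$. Define
\[\dot q_{\rm b}:=\omega\,(\nabla\omega-z)\cdot(\nabla\omega-\mathbf s(z)),\qquad\dot q_{\rm p}:=(v-u)\cdot\big(p-\mathbf s(u)T_g(p)-\mathbf w(u)\big).\]

\begin{lem}\label{lem:class}
Let $\Lambda_3$ be close to $\Lambda$ and $P_1>P_\Lambda$ close to $P_\Lambda$. For small $g$, for $|p|\le P_1$, boson momenta in $B_3$, and positions bounded by $R_1$, the following holds.
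\begin{enumerate}[(i)]
\item $\dot q_{\rm b}\gtrsim|\nabla\omega-z|^2$.
\item If $|u|\le r_5$, then $\dot q_{\rm p}\gtrsim|v-u|^2$.
\item If $|u|\ge r_4$, then $\dot q_{\rm p}+\sum_j\dot q_{\rm b}(z_j,k_j)\gtrsim1$ outside the cores of the $Z_\eb$, $\eb\in\mathcal I$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $c<(c_0+\sigma)/2$. Item~(i) is clear where $\mathbf s(z)=z$. Elsewhere,
\[\dot q_{\rm b}/\omega=|\nabla\omega-\mathbf s|^2+(|z|-s)(s-\nabla\omega\cdot\hat z)\gtrsim1.\]
For~(ii), at $g=0$ we have $\dot q_{\rm p}\ge|p-u|^2(1-\frac12\sigma|p+u|)$, and $\sigma(P_\Lambda+r_5)<2$. The correction due to $g$ is $O(g^2)|p-K(u)|^2$.

For~(iii), by compactness and continuity it suffices to consider the limiting values $g=0$, $\Lambda_3=\Lambda$, $P_1=P_\Lambda$, $\mathbf w=\gamma(\min(|u|,1/\sigma))\hat u$, and to prove positivity outside the interiors of the cores. Write $r:=|u|$ and $p=p_r\hat u+p_\perp$. Then
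\[\dot q_{\rm p}=\big(1-\tfrac\sigma2(p_r-r)\big)p_\perp^2+\begin{cases}(p_r-r)^2\big(1-\frac\sigma2(p_r+r)\big),&r\le1/\sigma,\\\frac\sigma2(r-p_r)(p_r-1/\sigma)^2,&r\ge1/\sigma.\end{cases}\]
As $p_r\le1/\sigma+\frac34\Lambda$, the first term is at least $\frac14p_\perp^2$ and the second is at least $-\frac14\sigma\Lambda^3$. On the other hand, a boson with $|z_j|\ge r_2$ contributes
\[\dot q_{\rm b}\ge(r_2-c_0)(\sigma\omega(\Lambda)-\Lambda)=\tfrac12\sigma\Lambda^3.\]
Assume that the sum in~(iii) is not positive. Then $|z_j|<r_2$ for all $j$, and $\dot q_{\rm p}\le0$. The latter forces either $p=u$ with $r\le1/\sigma$, or else $p_r\ge1/\sigma$ and $|p_\perp|\le\Lambda$. In both cases $|p-\hat u/c_0|\le1/c_0-r_4$. For $\eb$ close to $\hat u$, the configuration is thus in the interior of~\eqref{eq:core}.
\end{proof}

\subsection{Quantum estimate}
Let $\chi_{\rm in}^2+\chi_{\rm out}^2=1$ be functions of $u$, with $\chi_{\rm out}=0$ for $|u|\le r_4$ and $\chi_{\rm out}=1$ for $|u|\ge r_5$. Let $\zeta\in C_c^\infty(\R^d)$ equal $1$ on the ball of radius $R_1$, and set
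\[\Dc(\phi):=\|\zeta(u)(v-u)\phi\|+\|\Op(\zeta(z)(\nabla\omega-z))\,a\phi\|+\|\chi_{\rm out}\phi\|.\]

\begin{prop}\label{prop:prop}
For small $g\ne0$ and all $\psi\in\Hc_E$,
\[\int_1^\infty\Big(\Dc(\Zc\psi_t)^2+\|\Nc^{1/2}\Zc\psi_t\|^2+\|Y\Zc\psi_t\|^2\Big)\frac{dt}t\le C_g\|\psi\|^2.\]
\end{prop}

\begin{proof}
Let $\|\psi\|=1$ and $\phi:=\Zc\psi_t$. Since $r_6>r_5$, G{\aa}rding's inequality gives
\begin{equation}\label{eq:Y}
\|Y\phi\|^2\lesssim\Dc(\phi)^2+O(\tfrac1t).
\end{equation}

\step1 The observable and its derivative.\\
Choose $\xi,\xi_0,f\in C_c^\infty$ such that $\xi(z)=z$, $\nabla\xi_0=\mathbf s$, and $\nabla f=\mathbf w$ on the ball of radius $R_1$. This is possible because $\mathbf s$ and $\mathbf w$ are radial. Set $q:=\Op(\xi(z)\cdot k-\xi_0(z)\omega)$ and
\[Q:=\dG(q)+\Rea\big(\xi(u)\cdot p-\xi_0(u)(T_g(p)+V)\big)-f(u).\]
With $\tilde q:=q-(\xi(u)\cdot k-\xi_0(u)\omega)\varpi$, this equals $\Rea(\xi(u)\cdot P-\xi_0(u)\Hs)-f(u)+\dG(\tilde q)$ where $\varpi=1$. The symbol of $\tilde q$ vanishes at $z=u$, so
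\begin{equation}\label{eq:qtilde}
\|\langle y-x\rangle^{-d-1}\,t\tilde q\,\langle y-x\rangle^d\|\lesssim1.
\end{equation}
In particular, $Q$ commutes with slow observables up to $O(1/t)$.

By conservation of $P$ and $\Hs$, we have $\Db p=-i[V,\dG(k)]$ and $\Db(T_g+V)=-i[V,H_f]$. Using~\eqref{eq:comm}, we obtain on $\phi$
\begin{equation}\label{eq:DQ}
t\Db Q=\dG(\Op\dot q_{\rm b})+\Rea\Big((v-u+V')\cdot\big(p-\mathbf s(u)(T_g+V)-\mathbf w(u)\big)\Big)+\mathcal R+O(\tfrac1t),
\end{equation}
where
\[\mathcal R:=2t\Rea(iS^*\tilde q\,a)-t\Rea\big(i[\xi(u),S^*]\cdot k\varpi a-i[\xi_0(u),S^*]\,\omega\varpi a\big).\]
By Proposition~\ref{prop:dress}(ii), \eqref{eq:Y}, and~\eqref{eq:qtilde}, all terms of~\eqref{eq:DQ} that contain $V$, $V'$, or $S$ have expectation in $\chi_{\rm in}\phi$ bounded by
\[C|g|\big(\Dc(\phi)^2+\|\Nc^{1/2}\phi\|^2\big)+O(\tfrac1t).\]
Here we used $|p-\mathbf sT_g-\mathbf w|\lesssim\langle p\rangle|v-u|$ for $|u|\le r_5$.

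\step2 Lower bound.\\
Fix $P'\in(P_\Lambda,P_1)$, and let $Y_1(p)$ vanish for $|p|\le P'$ and equal $1$ for $|p|\ge P_1$. We claim that
\begin{equation}\label{eq:lower}
\Dc(\phi)^2\le C\langle\phi,t\Db Q\,\phi\rangle+C'\|\Nc^{1/2}\phi\|^2+C'\|\langle p\rangle^2Y_1\phi\|^2+O(\tfrac1t),
\end{equation}
with $C,C'$ independent of $g$. Up to $O(1/t)$, we may treat $\chi_{\rm in}\phi$ and $\chi_{\rm out}\phi$ separately. For the first, use Step~1, Lemma~\ref{lem:class}(i)--(ii), and G{\aa}rding's inequality.

The second vector has bounded energy, and it is annihilated up to $O(1/t)$ by $1-\hat Z_0$ and by each $\check Z_\eb$, where $\hat Z_0$ is a slight enlargement of $Z_0$. Replacing these operators, the energy cutoff, and $t\Db Q$ by their values at $g=0$ costs $O(g)\|\chi_{\rm out}\phi\|^2$. Since $\check Z^0_\eb=1$ on the core, Lemma~\ref{lem:class}(iii) and G{\aa}rding's inequality bound $\|\chi_{\rm out}\phi\|^2$ as required. This norm also controls $\Dc(\chi_{\rm out}\phi)$, so~\eqref{eq:lower} follows.

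Let $\beta(t):=t^{-1/2}\beta_0(t)$, where $\beta_0=1$ on $[2,\tau]$, $\supp\beta_0\subset[1,2\tau]$, and $|\beta_0'|\lesssim1/t$. Write $\tn F^2:=\int\beta^2\|F(t)\|^2dt$. We integrate the derivative of the bounded function $\langle\phi,Q\phi\rangle$. The terms containing $\Db\Zc$ are integrable by Lemma~\ref{lem:mono}. Hence, with $C_g$ independent of $\tau$,
\begin{equation}\label{eq:boot}
\tn{\Dc(\phi)}\lesssim\tn{\Nc^{1/2}\phi}+\tn{\langle p\rangle^2Y_1\phi}+C_g.
\end{equation}

\step3 The local number of bosons.\\
Let $\hat\phi(\lambda):=\int e^{it\lambda}\beta\phi\,dt$ and $\hat r:=(\Hs-\lambda)\hat\phi$. As $(i\partial_t-\Hs)(\beta\phi)=O(t^{-3/2})$, we have $\int\|\hat r\|^2d\lambda\le C_g$. The vector $\phi$ has energy at most $E+2$, so the range $\lambda>E+3$ contributes at most $C_g$ to all norms below. For $\lambda\le E+3$, use $(H_0-\lambda)\hat\phi=\hat r-V\hat\phi$. By Plancherel's theorem,
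\begin{equation}\label{eq:ell}
\tn{H_0\mathbf1_{H_0\ge E+4}\phi}\lesssim\tn{V\phi}+C_g\lesssim|g|\big(\tn{\Nc^{1/2}\phi}+\tn{\Dc(\phi)}\big)+C_g.
\end{equation}
This controls $\Nc^{1/2}\phi$ on all but finitely many sectors. On each remaining sector, set $\varphi_j:=\zeta((y_j-x)/\sqrt t)\phi$. Up to $O(t^{-1/2})$,
\[w_j\varphi_j=w_j\phi,\qquad\|(i\partial_t-H_0)\varphi_j\|\le\|V\phi\|,\qquad\|\mathsf v_j\varphi_j\|\lesssim\Dc(\phi).\]
The last bound follows from $\mathsf v_j=(\nabla\omega(k_j)-z_j)+(z_j-u)+(u-v)$. Apply~\eqref{eq:Hardy} to the Fourier transform of $\beta\varphi_j$, taking first $\delta$, then $\eta$, and then $g$ small. We obtain
\begin{equation}\label{eq:loc}
\tn{\Nc^{1/2}\phi}\le o(1)\tn{\Dc(\phi)}+C_g\qquad\text{as $g\to0$}.
\end{equation}

\step4 Supercritical momenta and conclusion.\\
We have $(H-\lambda)UY\hat\phi=U[V,Y]\hat\phi+UY\hat r$. By locality, $\|\Nc^{1/2}U^*\phi'\|\lesssim\|\Nc^{1/2}\phi'\|+|g|\|\phi'\|$. By Proposition~\ref{prop:dress}(iii), we can thus apply Proposition~\ref{prop:FGR} to $UY\hat\phi$ with
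\[\mathsf a\lesssim\|\Nc^{1/2}\hat\phi\|+|g|\|Y\hat\phi\|+g^{-2}\|\hat r\|.\]
Using $U=1+O(g)$ and $Y_1Y=Y_1$, together with~\eqref{eq:Y} and~\eqref{eq:ell}, we get
\[\tn{\langle p\rangle^2Y_1\phi}\lesssim(\e+C_\e|g|)\tn{\Dc(\phi)}+C_\e\tn{\Nc^{1/2}\phi}+C_g.\]
Insert this and~\eqref{eq:loc} into~\eqref{eq:boot}, and choose $\e$ and then $g$ small. This gives $\tn{\Dc(\phi)}\le C_g$. The statement follows from~\eqref{eq:Y} and~\eqref{eq:loc} as $\tau\to\infty$.
\end{proof}

We record a consequence. For $G\in C_c^\infty(\R^{d+1})$ and $\psi\in\Hc_E$,
\begin{equation}\label{eq:G}
\int_1^\infty\big\|(1+H_0)\big(G(P,\Hs)-G(P,H_0)\big)\Zc\psi_t\big\|^2\frac{dt}t\le C_g\|\psi\|^2.
\end{equation}
Indeed, by the Fourier and Duhamel formulas, the difference of the two operators is an integral of bounded operators times $Ve^{is\Hs+is'\cdot P}$. The exponential commutes with $\Zc$ up to $O((|s|+|s'|)/t)$, and $V\Zc$ is controlled by Proposition~\ref{prop:prop}. For the factor $H_0$, set $G_1(P,\lambda):=\lambda G(P,\lambda)$ and use $H_0G(P,\Hs)=G_1(P,\Hs)-VG(P,\Hs)$.

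\section{Asymptotic completeness}\label{sec:compl}
We now classify the remaining asymptotic vacua and conclude. Besides the cutoffs $Z_\eb$ of Section~\ref{sec:prop}, we use a second finite family with $c<r<r'<r_1$. Its directions are chosen so that, for small $g$, the cores cover the set
\begin{equation}\label{eq:cover}
r_1\le|u|\le r_5,\qquad v=u,\qquad|z_j|\le c\text{ for all $j$}.
\end{equation}

\subsection{Slow asymptotic vacua}
For a momentum configuration $\kappa=(p,k_1,\ldots,k_n)$ with $k_j\in\bar B_2$, define its total energy-momentum and its spread by
\[\operatorname{tot}\kappa:=\big(p+\textstyle\sum_jk_j,\,H_0(\kappa)\big),\qquad\operatorname{sp}\kappa:=\max_j|\nabla\omega(k_j)-v|.\]
Call $\kappa$ \emph{rigid} if $\operatorname{sp}\kappa=0$ and $|v|\le r_3$. The functions $T_g$ and $\omega$ are strictly convex, and $\omega(k)>r_3|k|$ on $\bar B_2$. Hence a rigid configuration with $n$ bosons and velocity $v_0$ is the unique minimizer of $H_0-v_0\cdot P$ among configurations with at least $n$ bosons. In particular, $\operatorname{tot}$ is injective on rigid configurations, and there is at most one of them for given $n$ and $P$.

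\begin{lem}\label{lem:slow}
If $\psi\in\Kc$ is annihilated by all the $Z_\eb^+$ of both families, then $\bar\Pi_\Omega\psi=0$.
\end{lem}

\begin{proof}
Write $\mu:=\mu_\psi$.

\step1 Support of $\mu$.\\
We have $(1-\Zc)\psi_t\to0$. By Proposition~\ref{prop:prop}, $\mu$ is carried by the set where $u=v$, $|u|\le r_5$, and $z_j=\nabla\omega(k_j)$. We may thus view it as a measure on momentum configurations. By~\eqref{eq:G}, its image under $\operatorname{tot}$ is the joint spectral measure of $(P,\Hs)$ in $\psi$.

Let $\chi(u)$ be positive exactly for $|u|>r_1$. For the second family, $Z_\eb\chi\psi_t\to0$ gives $\int(Z_\eb^0\chi)^2d\mu\lesssim|g|\int\chi^2d\mu$. Summing over $\eb$ and using~\eqref{eq:cover}, we find that $|v|\le r_1$ on $\supp\mu$.

\step2 Localization near a non-rigid configuration.\\
We shall prove that all points of $\supp\mu$ are rigid. Suppose that $\kappa_*\in\supp\mu$ is not, and let $v_0$ be the velocity of its particle. It consists of a rigid configuration $\kappa_0$ and of $\ell\ge1$ bosons with velocities different from $v_0$. Choose $0<\e<\Lambda/4$ such that these velocities are at distance more than $5\e$ from $v_0$.

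Any other configuration with $|v|\le r_3$ and the same energy-momentum as $\kappa_0$ has fewer bosons and is not rigid. By compactness, after decreasing $\e$, there is a neighborhood $\mathcal O$ of $\operatorname{tot}\kappa_0$, at energies below $E$, such that
\begin{equation}\label{eq:gap}
\operatorname{tot}\kappa\in\mathcal O,\quad|v|\le r_3,\quad\operatorname{sp}\kappa\le2\e\qquad\Longrightarrow\qquad\operatorname{sp}\kappa<\e,\quad|v-v_0|<\e.
\end{equation}
On $\Hc\otimes\Fc$, with $b,b^*$ acting on the second factor, set
\[\Hs^\ex:=\Hs\otimes1+1\otimes H_f,\qquad\mathsf G:=G(P,\Hs)\Gamma(\varpi_1)\otimes\varpi_2^{\otimes\ell}.\]
Here $G\in C_c^\infty(\mathcal O)$ equals $1$ at $\operatorname{tot}\kappa_0$, and $\varpi_1\in C_c^\infty(B_2)$ equals $1$ on $B_1$. The function $\varpi_2\in C_c^\infty$ equals $1$ at the $\ell$ momenta above and is supported in $|\nabla\omega-v_0|>4\e$. The operator $\mathsf G$ vanishes unless the second factor has $\ell$ bosons, and it commutes with $\Hs^\ex$.

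Let $\alpha$ be a function of $z-u$ that rises from $0$ to $\pi/2$ in the shell $\e\le|z-u|\le2\e$. The unitary $R_t:=\exp\mathsf A[\alpha]$, where $\mathsf A[\alpha]:=b^*\alpha a-a^*\alpha b$, moves distant bosons to the second factor. Let $\chi_0(u)$ equal $1$ for $|u|\le r_1+\Lambda/2$ and be supported in $|u|<r_2$. Set
\[\mathcal W_t\varphi:=\mathsf G\,e^{it\Hs^\ex}\chi_0R_t(\varphi_t\otimes\Omega),\qquad\varphi\in\Hc_E.\]

\step3 Strong convergence of $\mathcal W_t$.\\
It suffices to consider $\varphi$ in the dense set of~\eqref{eq:maxvel}. Since $\alpha$ vanishes near the particle, locality gives $t\Db\mathsf A[\alpha]=\mathsf A'+O(1/t)$, where
\[\mathsf A':=\mathsf A[\nabla\alpha\cdot(\nabla\omega-z)]-\mathsf A[\nabla\alpha]\cdot(\dot x-u).\]
Both $\mathsf A'$ and $\dot x$ commute with $\mathsf A[\alpha]$ up to $O(1/t)$. Therefore
\[t\,\Db(\chi_0R_t)=\chi_0R_t\mathsf A'+R_t\nabla\chi_0\cdot(\dot x-u)+O(\tfrac1t).\]
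Applied to $\varphi_t\otimes\Omega$, the two main terms are supported in the following set $\mathcal S$ of positions: $u\in\supp\chi_0$; all bosons of the first factor satisfy $|z_j-u|\le2\e$; and either $u\in\supp\nabla\chi_0$ or some boson of either factor lies in the shell. Let $\chi_1=1$ on $\supp\chi_0$ be supported in $|u|<r_2$. For $\Xi$ in $\Hc_E\otimes\Fc$ and $\Xi_t:=e^{-it\Hs^\ex}\Xi$, we get
\begin{multline*}
\big|\tfrac d{dt}\langle\Xi,\mathcal W_t\varphi\rangle\big|\le\tfrac Ct\|(N+1)^{1/2}\mathbf1_{\mathcal S}\mathsf G\Xi_t\|\big(\Dc(\chi_1\varphi_t)+\|V'\chi_1\varphi_t\|\big)+O(t^{-2})\|\Xi\|.
\end{multline*}
As $\chi_1\varphi_t=\chi_1\Zc\varphi_t+O(t^{-1/2})$, the last bracket lies in $L^2(dt/t)$ by Proposition~\ref{prop:prop}.

It remains to bound the factor containing $\Xi_t$ by $C_g\|\Xi\|$ in $L^2(dt/t)$. Near $\mathcal S$, we may insert $\Zc$ in front of $\Xi_t$ up to $O(1/t)$. By~\eqref{eq:G}, we may then replace $G(P,\Hs)$ by $G(P,H_0)$. On $\mathcal S$ and on the support of the resulting symbol, consider the following quantities: $v-u$; $\nabla\omega(k_j)-z_j$ for the bosons of the first factor; and $\zeta(z_j)(\nabla\omega(k_j)-z_j)$ for those of the second.

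These cannot all vanish. If they did, \eqref{eq:gap} would give $|u-v_0|<\e$, so $u\notin\supp\nabla\chi_0$, and no boson of the first factor would lie in the shell. No boson of the second factor would lie there either, by the choice of $\varpi_2$. This contradicts the definition of $\mathcal S$.

By compactness and G{\aa}rding's inequality, our factor is thus controlled by the quantizations of these quantities. The first two kinds are bounded by Proposition~\ref{prop:prop}. For the third, $\nabla\omega-z=-t^{-1}e^{-it\omega}ye^{it\omega}$ and $\int_1^\infty|y/t|^2\mathbf1_{|y|\le Ct}\frac{dt}t\le C^2$. Hence $\mathcal W_t\varphi$ is a Cauchy family.

\step4 Rigidity.\\
We have $b(h_t)R_t(\psi_t\otimes\Omega)=R_t(a(\sin\alpha\,h_t)\psi_t\otimes\Omega)$. Uniformly for bounded $u$, the function $\sin\alpha(z-u)h_t$ equals $(\sin\alpha(\nabla\omega-u)h)_t+o(1)$, and these profiles form a compact subset of $\mathfrak h$. As $\psi\in\Kc$ and $\ell\ge1$, it follows that $\mathcal W_t\psi\to0$ weakly. By Step~3, it tends to zero in norm.

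On the other hand, $R_t$ commutes with $V$ and with functions of $\Hs^\ex$ and of the total momentum up to $O(1/t)$. As in~\eqref{eq:G}, we may thus replace $G(P,\Hs)$ by $G(P,H_0)$ in $\M\|\mathcal W_t\psi\|^2$. This mean is then the integral against $\mu$ of a continuous nonnegative symbol, which is positive at $\kappa_*$. This contradiction shows that $\mu$ is carried by rigid configurations.

\step5 Conclusion.\\
By Step~1, the spectral measure of $\psi$ is carried by the finitely many disjoint graphs $E^{(n)}(P)$ formed by rigid configurations. Hence $\psi_t=\sum_ne^{-itE^{(n)}(P)}\psi^n$ for some vectors $\psi^n$. The multiplication operator $F:=\min(\operatorname{sp},1)$ commutes with $P$, so cross terms average out and
\[\textstyle\sum_n\langle\psi^n,F\psi^n\rangle=\M\langle\psi_t,F\psi_t\rangle=\int F\,d\mu=0.\]
Since $F>0$ almost everywhere on each sector with at least one boson, $\bar\Pi_\Omega\psi=0$.
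\end{proof}

\subsection{Proof of the main results}\label{sec:concl}
The commuting operators $Z_\eb^+$ split $\Kc$ into a bounded number of invariant subspaces. Each of them is covered by Lemma~\ref{lem:run} or by Lemma~\ref{lem:slow}.

We now return to $H$. Let $\Kc_+$ be the space of vectors $\psi$ of energy below $E$ such that $a(h_t)e^{-itH}\psi\to0$ for all $h$. By locality $\|[a(h_t),U]\|\to0$, so $\Kc_+=U\Kc$. Since $U=1+O(g)$, we have shown that
\begin{equation}\label{eq:final}
\M\|\bar\Pi_\Omega e^{-itH}\psi\|^2\le o(1)\|\psi\|^2\qquad\text{uniformly for $\psi\in\Kc_+$, as $g\to0$}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For $h\in C_c^\infty$, we have $\sup_x|\langle h_t,\rho_x\rangle|\lesssim\langle t\rangle^{-d/2}$. By Cook's method, the limits $a_+^\#(h):=\lim_{t\to\infty}e^{itH}a^\#(h_t)e^{-itH}$ exist on vectors of bounded energy. They satisfy the canonical commutation relations, and $a_+(h)$ lowers the energy by at least $m$; see~\cite{HK,DG}.

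The space $\Hc_\bd$ is spanned by vectors with $H\varphi=\lambda(P)\varphi$ for a Borel function $\lambda$. For these, $\|\mathbf1_{|y-x|\ge\ell}\,ae^{-itH}\varphi\|$ is independent of $t$ and small for large $\ell$. Hence $a_+(h)\varphi=0$. It follows that $W_+$ is a well-defined intertwining isometry.

If $\psi\in\Kc_+$ is orthogonal to $\Hc_\bd$, Wiener's theorem in each fiber gives $\M\|\Pi_\Omega e^{-itH}\psi\|^2=0$. Then $\psi=0$ by~\eqref{eq:final}. Thus $\Kc_+=\mathbf1_{H<E}\Hc_\bd$.

Finally, we argue by induction on the energy, starting below the spectrum. Let $E'\le E$, and assume that $\operatorname{Ran}W_+$ contains all vectors of energy below $E'-m$. Let $\psi\perp\operatorname{Ran}W_+$ have energy below $E'$. Then $a_+(h)\psi$ is orthogonal to $\operatorname{Ran}W_+$ and has energy below $E'-m$, so it vanishes. Hence $\psi\in\Kc_+\subset\operatorname{Ran}W_+$, and $\psi=0$. The statement for $W_-$ follows by time reversal.
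\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Apply~\eqref{eq:final} to measurable families of eigenvectors. For almost every $P$, each normalized eigenvector $\varphi$ of $H(P)$ below $E$ then satisfies $|\langle\Omega,\varphi\rangle|^2\ge\frac34$. There cannot be two orthogonal such vectors. Proposition~\ref{prop:FGR} holds in each fiber, with the same proof. Taking $\mathsf a=0$, it gives $\|\mathbf1_{|p|\ge P_\Lambda+\e}\varphi\|\le\frac12$. As $p=P$ on the vacuum, this proves~(i).

The first part of~(ii) follows from~(i) and Theorem~\ref{th:main}. Modes with $|k|>\Lambda$ are free, so they stay empty if they are empty initially. The bounds on the number of outgoing bosons then follow from conservation of momentum and energy.
\end{proof}

\end{document}
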